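\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\kk}{\Bbbk}
\newcommand{\g}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\gt}{\widetilde{\mathfrak g}}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\RR}{\mathcal R}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\La}{\Lambda}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\pa}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
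\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Conv}{Conv}

\begin{document}

\title[Exceptional characteristics for Lusztig's conjectures]
{Exceptional characteristics for Lusztig's conjectures on representations of semi-simple Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bezrukavnikov and Mirkovi\'c proved Lusztig's conjecture on representations of a simple Lie algebra with a nilpotent $p$-character for all $p$ outside an unspecified finite set. We bound this set from both sides. The product of its elements is at most $2^{h^{26\dim G}}$, where $h$ is the Coxeter number. This is an explicit bound for all nilpotent $p$-characters, and for the zero $p$-character it improves Fiebig's bound in large rank. In the other direction, for a classical group of large rank $n$, Lusztig's character formula fails for every prime $p$ with $h<p\le n^{n/2400}$. So torsion in the intersection cohomology of Schubert varieties grows faster than exponentially, and the product of the exceptional primes does have doubly exponential size.
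\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Let $G$ be an almost simple, simply connected group of rank $n\ge2$ with Lie algebra $\g$ and Coxeter number $h$. Lusztig conjectured in \cite[17.2]{Lu} that, in characteristic $p$, the numerical invariants of $\g$-modules with a nilpotent $p$-character $e$ are governed by a canonical basis in the K-theory of the Springer fiber of $e$. Bezrukavnikov and Mirkovi\'c \cite{BM} constructed this basis and proved the conjecture for all but finitely many $p$. As they point out in \cite[5.1.6]{BM}, their argument does not say which primes must be left out. Call a prime $p>h$ \emph{exceptional} if the conjecture fails for some $e$, and let $D(G)$ be the product of the exceptional primes.

The earlier quantitative results known to us concern $e=0$, where the conjecture amounts to Lusztig's character formula for $G$. That formula was established for large $p$ in \cite{AJS}, and Fiebig \cite{Fi} found an explicit number $U$ beyond which it holds. The number $U$ is built from the factorial of the largest stalk rank of a Bott--Samelson sheaf. For classical groups this sheaf comes from a word whose length has order $n^3$, and $\log\log U$ has order $n^3$ as well. On the other side, Williamson \cite{W1,W2} showed that the formula fails for some primes of size $c^n$ with $c>1$. The growth estimate is proved in the appendix to \cite{W1}, written with Kontorovich and McNamara, and rests on work of Bourgain and Kontorovich. For recent work on the frequency of torsion at a fixed prime see \cite{BT}.

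We prove that
$$D(G)\le 2^{h^{26\dim G}},$$
so the conjecture holds for every $e$ as soon as $p$ exceeds this number. For classical groups the double logarithm of this bound has order $n^2\log n$. We also prove that for classical groups of large rank \emph{every} prime between $h$ and $n^{n/2400}$ is exceptional. Together the two results give
\begin{equation}\label{both}
c\,n\log n\ \le\ \log\log D(G)\ \le\ C\,n^2\log n
\end{equation}
with absolute constants $c,C>0$. We have not closed the gap in \eqref{both}. Nor do we determine the order of the largest exceptional prime, which the two theorems place between $n^{n/2400}$ and $2^{h^{26\dim G}}$.

For the upper bound we replace the noncommutative Springer resolution of \cite{BM} by a Morita equivalent algebra of controlled size, and estimate the discriminant of its trace form at $e$. The algebra is computed by restriction to a Kostant section, a method taken from \cite{BF,Do,MR}. Its size is kept small by the use of singular Bott--Samelson modules \cite{W3} attached to piecewise linear paths, as in the path and gallery models (cf.\ \cite{GL}). The use of the radical to detect trivial decomposition maps is due to Geck and Thiel \cite{Th}.

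For the lower bound we use Williamson's method \cite{W2}, which has its origins in examples of Braden and Polo: one finds a smooth fiber of a Bott--Samelson map and computes the Euler number of its normal bundle. In \cite{W1,W2} each strand of the wiring diagram contributes a bounded number of factors to the Euler class on average. We arrange that it contributes about $\log n$ factors. The pattern that allows this is the one underlying the large Bruhat hypercubes of Ellenberg, Libedinsky, Plaza, Simental and Williamson \cite{ELPSW}. We then make the Euler number a multiple of a prescribed integer by writing out the digits of that integer, so no analytic number theory is needed.

\medskip
Section \ref{s1} contains the statements and the facts quoted from \cite{BM}. The small tilting generator is constructed in section \ref{s2}, and the upper bound is proved in section \ref{s3}. Section \ref{s4} proves the lower bound and does not depend on sections \ref{s2} and \ref{s3}.

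\subsection{Notations and conventions}
We take $G$ split over $\Z$ and work over $R=\Z[1/h!]$. Put
$$d=\dim G=n(h+1),\qquad \nu=nh/2,\qquad L=\nu(h+1)=hd/2.$$
Thus $\nu$ is the number of positive roots. We have $h\ge n+1\ge3$, $8\le d<h^2$ and $L<h^3/2$.

Fix a maximal torus $T$ and the Borel subalgebra $\fb=\fh\oplus\fn$ whose roots are the negative ones. Let $\La\supset Q$ be the weight and root lattices, $W$ the Weyl group and $\omega_i$ the fundamental weights. Fix a Chevalley basis with $\mathfrak{sl}_2$-triples $e_\al,h_\al,f_\al$, and let $f\in\fn$ be the sum of the $f_\al$ over simple $\al$. The ring $S=\OO(\fh)$ is graded with $\La$ in degree one.

The group $W\ltimes Q$ is generated by the reflections in the walls $\pa{\cdot}{\al^\vee}\in\Z$. Let $\mathfrak A_0$ be the fundamental alcove and $I_\aff$ the set of reflections in its walls. We write $\gt$ for the variety of pairs consisting of a Borel subalgebra and an element of it, and we identify $\g$ with $\g^*$. The letter $\kk$ stands for an algebraic closure of $\mathbb F_p$.

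\section{Exceptional primes: statements and preliminaries}\label{s1}

\subsection{Lusztig's conjecture}\label{conj}
Let $p>h$, let $e\in\g_\kk$ be nilpotent, and let $C$ be a maximal torus of its centralizer. Let $\mathcal M_{\kk,e}$ be the principal block of the category of finite dimensional $X^*(C)$-graded $\g_\kk$-modules with $p$-character $e$ \cite[1.6.6]{BM}. The group $X^*(C)$ acts on it by shifts. By the \emph{Cartan datum} of such a category we mean the $X^*(C)$-set of its indecomposable projectives, together with the dimensions of the Hom spaces between them.

The modular part of \cite[17.2]{Lu}, as recalled in \cite[5.3.7]{BM}, identifies this datum with one defined by the canonical basis for the corresponding complex nilpotent orbit. We use two facts about it. The predicted datum does not depend on $p$, and the prediction is correct for $p\gg0$ \cite[6.1.2]{BM}.

\subsection{Main results}

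\begin{Thm}\label{upper}
We have $D(G)\le2^{h^{26d}}$. In particular, if $p>2^{h^{26d}}$, then Lusztig's conjecture holds for all nilpotent $e\in\g_\kk$.
\end{Thm}

Following \cite{W1}, call $p$ a \emph{torsion prime for $SL_N$} if, on some Schubert variety in the complex flag variety of $SL_N$, the indecomposable parity sheaf with coefficients in $\mathbb F_p$ and the rational intersection complex have stalks of different graded dimensions. Equivalently, the $p$-canonical basis for the symmetric group $\mathfrak S_N$ differs from the Kazhdan--Lusztig basis.

\begin{Thm}\label{lower}
Let $n$ be sufficiently large.

a) Every prime $p\le n^{n/2400}$ is a torsion prime for $SL_n$.

b) If $G$ is a classical group of rank $n$ and $h<p\le n^{n/2400}$, then Lusztig's character formula fails for $G_\kk$, and $p$ is exceptional.
\end{Thm}

\begin{Cor}
For classical $G$ of large rank, \eqref{both} holds. The smallest non-exceptional prime $p>h$ lies between $n^{n/2400}$ and $h^{27d}$.
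\end{Cor}

\begin{proof}
Combine the two theorems with Chebyshev's bound $\sum_{p\le x}\log_2p\ge x/2$, valid for large $x$.
\end{proof}

\subsection{The noncommutative Springer resolution}\label{BMfacts}
We recall what we need from \cite{BM}.

The extended affine braid group acts on the derived category of $G\times\Gm$-equivariant coherent sheaves on $\gt$. The element $\theta_\la$ acts by tensoring with $\OO(\la)$. Over the regular locus of $\g$, a finite simple reflection acts by pull-back under the corresponding involution of $\gt$ \cite[1.1.1, 1.3.2]{BM}.

For $s\in I_\aff$ there is a reflection functor $\RR_s$. If $s$ is finite, then $\RR_s=\pi_s^*\pi_{s*}$, where $\pi_s$ is the projection of $\gt$ to its analogue for the minimal parabolic of type $s$. The remaining $\RR_s$ is the conjugate of a finite one by a braid whose image in $W\ltimes\La$ conjugates the two reflections \cite[2.1, 2.3]{BM}. For a sequence $J=(s_1,\dots,s_k)$ put $\Xi_J=\RR_{s_1}\cdots\RR_{s_k}\OO$. Then the following hold.

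\begin{enumerate}
\item[(I)] Each $\Xi_J$ is a vector bundle. Every sufficiently large finite sum $\EE$ of the $\Xi_J$ is a tilting generator over $R$ and after base change to a field. The algebra $A=\End(\EE)$ is projective over $\OO(\g)$, and its formation commutes with flat base change and with passage to such fields \cite[1.5.1, 1.5.3, 2.5]{BM}.
\item[(II)] For every $p>h$ the category $\mathcal M_{\kk,e}$ is equivalent, compatibly with shifts, to the category of finite dimensional $X^*(C)$-graded right modules over $A_e=A\otimes_{\OO(\g)}\kk_e$ \cite[1.6.7, 5.1.1, 5.2.1]{BM}.
\end{enumerate}

\subsection{The case $e=0$}
The next statement is well known.

\begin{Lem}\label{LCF}
If the conjecture holds for $p>h$ and $e=0$, then Lusztig's character formula holds for $G_\kk$.
\end{Lem}

\begin{proof}
All restricted baby Verma modules in the principal block have the same composition multiplicities $m_i>0$, and the ungraded Cartan matrix is $(|W|m_im_j)$. So the Cartan datum determines their length $\ell_p=\sum m_i$. Hence $\ell_p=\ell_{p'}$ for $p'\gg0$.

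For the quantum group at a $p$-th root of unity, Lusztig's formula holds for all $p>h$, and the length $\ell$ of the corresponding baby Verma module does not depend on $p$ \cite{AJS,ABG}. Reducing irreducible quantum modules modulo $p$ gives $\ell_p\ge\ell$. Equality holds exactly when those with restricted highest weight in the block remain irreducible. This is the case for $p'\gg0$ by \cite{AJS}. So it is the case for $p$, and this is the character formula.
\end{proof}

\section{A small tilting generator}\label{s2}

\subsection{Restriction to a Kostant section}
Define $\kappa:\fh\to\gt$ by $\kappa(\xi)=(\fb,\xi+f)$. For a $G$-equivariant vector bundle $\FF$ put $\Psi(\FF)=\kappa^*\FF$. The element $\xi+f$ of $\g$ stabilizes $\kappa(\xi)$, so it acts on $\Psi(\FF)$ by an $S$-linear operator $X$.

The map $\kappa$ is equivariant for dilations composed with conjugation by $\rho^\vee$. So if $\FF$ is also $\Gm$-equivariant, then $\Psi(\FF)$ is graded and $X$ has degree one. We allow degrees in $\frac12\Z$. For example, $\Psi(\OO(\la))=S$ with $X=\la$. For a $G$-module $V$ we have $\Psi(V\otimes\OO)=V\otimes S$ with $X=\xi+f$, and the weight space $V_\mu$ lies in degree $-\pa\mu{\rho^\vee}$.

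Let $\ch\FF\in\Z[\La]$ be the character of $T$ on the fiber of $\FF$ at $(\fb,0)$.

\begin{Lem}\label{ff}
The eigenvalues of $X$ on $\Psi(\FF)$ are the weights in $\ch\FF$. Over $R$ or over $\Q$, the functor $\Psi$ identifies $\Hom_G(\FF,\FF')$ with the space of $S$-linear maps $\Psi(\FF)\to\Psi(\FF')$ that commute with $X$.
\end{Lem}

\begin{proof}
The regular semi-simple part of $\gt_\Q$ is $G/T\times\fh^{reg}$. For regular $\xi$ the point $\kappa(\xi)$ is conjugate to $(\fb,\xi)$, where $\xi$ acts on the weight space of weight $\mu$ by $\mu(\xi)$. This proves the first claim.

It also shows that a map commuting with $X$ is generically equivariant for the stabilizer. So it comes from a unique equivariant rational map from $\FF$ to $\FF'$. The pull-back of this rational map under $G\times\fh\to\gt$, $(g,\xi)\mapsto g\kappa(\xi)$, is regular. In every geometric fiber over $R$, the image of $G\times\fh$ contains all pairs whose second entry is a regular element of $\g$ (Kostant; see \cite{Ri}). Hence it contains every point of codimension one of $\gt$. A pole at such a point would remain a pole after pull-back. Since $\gt$ is normal, the rational map is regular.
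\end{proof}

\subsection{Reflection functors}
For $K\subsetneq I_\aff$ the finite group $W_K$ embeds in $W$ by taking linear parts. Let $S^K$ be its ring of invariants, and let $\Delta_K$ be the product of the positive roots whose reflections lie in its image. Since $|W|$ is invertible in $R$, for $I\subset K$ the ring $S^I$ is a free Frobenius extension of $S^K$, with trace
\begin{equation}\label{dem}
a\mapsto\sum_{w\in W_K/W_I}w\,(a\Delta_I/\Delta_K);
\end{equation}
see \cite{De}.

Consider pairs $(M,X)$, where $M$ is a graded projective $S$-module and $X$ is an endomorphism of $M_\Q$ of degree one. Choose $v\in\La_\Q$ fixed by the affine action of $W_K$. Put
$$R_K(M)=S\otimes_{S^K}M,\qquad X-v=1\otimes(X-v).$$
This does not depend on $v$, because two choices differ by an element of $S^K_\Q$.

\begin{Lem}\label{refl}
a) If $\FF$ and $\RR_s\FF$ are vector bundles, then $\Psi(\RR_s\FF)\cong R_s\Psi(\FF)$ up to a shift of grading.

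b) If $s_1\cdots s_k$ is a reduced word for the longest element of $W_K$, then $R_K(M)$ is a graded direct summand of $R_{s_1}\cdots R_{s_k}(M)$.
\end{Lem}

\begin{proof}
a) Only the regular locus matters. For a simple root $\al$ we have
$$\Ad(\exp(-ce_\al))(\xi+f)=\xi-ch_\al+f+c(\al(\xi)-c)e_\al .$$
So for $s=s_\al$ the fiber product of $\pi_s\kappa$ and $\pi_s$ is the scheme $c(\al(\xi)-c)=0$. The map $(\xi,c)\mapsto(\xi,\xi-ch_\al)$ identifies it with $\fh\times_{\fh/s}\fh$. Its projection to $\gt$ is $\exp(ce_\al)\kappa(\xi-ch_\al)$. Base change now gives the claim for finite $s$.

Taking $c=\al(\xi)$, we see that the braid generator attached to $s_\al$ twists the $S$-module structure by $s_\al$. The element $\theta_\la$ adds $\la$ to $X$. Thus braids act on pairs $(M,X)$ through $W\ltimes\La$, and conjugation gives the claim for the affine reflection.

b) The same $v$ can be used for all the $s_i$. So it suffices to split the bimodule map
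$$S\otimes_{S^K}S\to S\otimes_{S^{s_1}}S\otimes\cdots\otimes_{S^{s_k}}S,\qquad a\otimes b\mapsto a\otimes1\otimes\cdots\otimes1\otimes b.$$
Both sides are Frobenius algebras over the left copy of $S$. The map preserves the traces up to sign, because $\partial_{s_1}\cdots\partial_{s_k}$ is the trace of $S$ over $S^K$. The orthogonal complement of the image gives the splitting.
\end{proof}

\subsection{Modules attached to paths}\label{paths}
Fix a rational point $y_0$ in the interior of $\mathfrak A_0$. Put
$$\mathfrak B=\{\la\in Q:\ |\pa{y_0-\la}{\al^\vee}|\le h+1\ \text{ for all roots }\al\}.$$
For $\la\in\mathfrak B$ let $y$ be the dominant $W$-conjugate of $y_0-\la$. We choose a path $\gamma$ from $0$ to $y$.

If $h\le30$, let $\gamma$ be the straight segment. Otherwise $G$ is classical. In the usual coordinates we have $y_1\ge y_2\ge\cdots\ge0$; here we normalize $y_{n+1}=0$ in type $A$, and apply the diagram automorphism if necessary in type $D$. Then put
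$$\gamma(t)=(\min(t,y_i))_i,\qquad 0\le t\le y_1 .$$

In both cases $\gamma$ always moves in a dominant direction. So it meets each wall in a connected set, and it meets at most $L$ walls that do not contain $0$. Cut $\gamma$ wherever it turns or reaches a new wall. This gives $s\le L+n+1\le h^3$ segments.

Fold $\gamma$ into the closure of $\mathfrak A_0$. We get a path with vertices $v_0=0,v_1,\dots,v_s=y_0$. Let $W_{K_j}$ be the stabilizer of $v_j$, let $W_{I_j}$ be the pointwise stabilizer of $[v_j,v_{j+1}]$, and put $\delta_j=v_{j+1}-v_j\in S_\Q^{I_j}$. Note that $I_{s-1}=\emptyset$. Define a graded commutative $S$-algebra
$$M_\la=S^{I_{s-1}}\otimes_{S^{K_{s-1}}}S^{I_{s-2}}\otimes\cdots\otimes_{S^{K_1}}S^{I_0}.$$
Let $X$ be multiplication by $y_0-\sum_j\delta_j$, where $y_0$ is placed in the leftmost factor and $\delta_j$ in the factor $S^{I_j}$.

Let $Z_\la$ be the set of sequences $z=(u_1,\dots,u_{s-1})$, with $u_j$ running over fixed representatives of $W_{K_j}/W_{I_{j-1}}$. Let $w_j\in W$ be the linear part of $u_{s-1}\cdots u_{j+1}$. Each $z$ gives a homomorphism
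$$M_\la\to S,\qquad m=a_{s-1}\otimes\cdots\otimes a_0\ \mapsto\ m(z)=\prod_j w_j(a_j).$$
Together these identify $M_\la$ with $S^{Z_\la}$ after the roots are inverted. The eigenvalue of $X$ at $z$ is $\mu(z)=y_0-\sum_j w_j\delta_j$. By \eqref{dem}, $M_\la$ is a Frobenius algebra over $S$, with trace
\begin{equation}\label{int}
\int m=\sum_z m(z)/\varepsilon(z).
\end{equation}
Here $\varepsilon(z)$ is a product of $l_\la=\sum_j\deg(\Delta_{K_j}/\Delta_{I_{j-1}})$ roots. The number $l_\la$ counts the walls newly reached by $\gamma$, so $l_\la\le L$. The module $M_\la$ has a homogeneous basis in degrees between $0$ and $l_\la$.

\begin{Prop}\label{Ela}
a) There is a $G\times\Gm$-equivariant direct summand $\EE_\la$ of some $\Xi_J$ such that $\Psi(\EE_\la)=M_\la$, after a shift of grading.

b) The characters $\ch\EE_\la$, $\la\in\mathfrak B$, have the same $\Q$-span as the $e^\la$, $\la\in\mathfrak B$. All their weights $\mu$ satisfy $|\pa\mu{\al^\vee}|\le h+1$ for every root $\al$.

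c) The rank of $\EE_\la$ is at most $h^{4d}$.
\end{Prop}

\begin{proof}
a) The module $R_{K_{s-1}}\cdots R_{K_1}(S)$ is given by the same formula as $M_\la$, with each $S^{I_j}$ replaced by $S$. By induction on $j$, its operator $X$ is also given by the same formula. Averaging over the groups $W_{I_j}$ exhibits $M_\la$ as a summand. By Lemma \ref{refl}, $M_\la$ is then a graded summand of some $\Psi(\Xi_J)$. Lemma \ref{ff} lifts the idempotent to $\Xi_J$.

b) The functor $R_s$ replaces an eigenvalue $\mu$ of $X$ by the pair $\mu,s\mu$. So $\mu(z)\in Q$. Each $\delta_j$ is $W$-conjugate to the corresponding segment of $\gamma$. These segments are dominant vectors with sum $y$. Therefore
$$y_0-\mu(z)=\sum_j w_j\delta_j\in\Conv(Wy).$$
This gives $\mu(z)\in\mathfrak B$, and hence the bound on the weights.

It also gives $|y_0-\mu(z)|\le|y_0-\la|$ in a $W$-invariant norm, with equality only if $y_0-\mu(z)\in Wy$. In that case $\mu(z)=\la$, because $y_0$ has trivial stabilizer in $W\ltimes Q$. Equality is attained for the $z$ that unfolds the path back to $\gamma$. So the matrix expressing the $\ch\EE_\la$ through the $e^\mu$ is triangular with nonzero diagonal.

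c) The rank is $\prod_j[W_{K_j}:W_{I_{j-1}}]$. The index $[W_K:W_I]$ counts the chambers of $W_K$ inside a chamber of $W_I$, so it is at most $2^{\deg(\Delta_K/\Delta_I)}$. Hence the rank is at most $2^L=2^{hd/2}$. This is at most $h^{4d}$ when $h\le30$.

Let $h>30$. The index at $\gamma(t)$ is the size of the orbit of the incoming direction $(1,\dots,1,0,\dots,0)$ under the stabilizer of $\gamma(t)$. Note that $y_1\le h+1$.

There are at most $2(h+1)$ values $t>0$ with $2t\in\Z$. For these we bound the index by $3^n$.

Let $2t\notin\Z$. Suppose that $k$ coordinates are moving, and that $j$ of the others are congruent to $\pm t$ modulo $\Z$. The stabilizer permutes these $k+j$ coordinates, with signs determined by the permutation, and does not mix them with the rest. So the index is at most $\binom{k+j}{j}\le h^j$. At most $n$ coordinates stop before the end of the path, and each contributes to $j$ for at most $2(h+1)$ values of $t$.

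Altogether the rank is at most $3^{2d}h^{2d}\le h^{3d}$.
\end{proof}

\subsection{The generator}
Put $\EE'=\bigoplus_{\la\in\mathfrak B}\EE_\la$, $A'=\End(\EE')$, $M=\prod_\la M_\la$ and $Z=\coprod_\la Z_\la$. Since $|\mathfrak B|\le(2h+3)^n\le h^d$, the rank $r$ of $\EE'$ satisfies
$$r\le h^{5d}.$$
Choose $\EE$ in \ref{BMfacts} so that $\EE'$ is a direct summand of it. Then $A'=\epsilon A\epsilon$ for a $G$-invariant idempotent $\epsilon$.

\begin{Prop}\label{gen}
Let $F$ be an algebraically closed field over $R$, and let $e\in\g_F$ be nilpotent. Then $\epsilon$ kills no irreducible $A_e$-module. Hence $A_e$ and $A'_e$ have equivalent categories of $X^*(C)$-graded modules.
\end{Prop}

\begin{proof}
The class of an equivariant bundle in $K(\gt_F)$ is obtained from its character by substituting $[\OO(\mu)]$ for $e^\mu$. By Steinberg's theorem \cite{St}, $K(\gt_F)_\Q$ is spanned by the $[\OO(\mu)]$ with $\mu$ conjugate to a sum of distinct fundamental weights. Such $\mu$ satisfy $|\pa\mu{\al^\vee}|\le h-1$.

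Given such a $\mu$, choose $\omega$ minuscule or zero with $\mu+\omega\in Q$. Tensoring with the $G$-module of highest weight $\omega$ shows that a positive multiple of $[\OO(\mu)]$ equals $\sum_{\omega'\in W\omega}[\OO(\mu+\omega')]$. All the $\mu+\omega'$ lie in $\mathfrak B$. So by Proposition \ref{Ela}(b) the classes $[\EE_\la]$ span $K(\gt_F)_\Q$.

An irreducible $A_e$-module corresponds to a complex $\mathcal L$ with proper support. If $\epsilon$ kills the module, then the Euler characteristics $\chi(\EE_\la,\mathcal L)$ all vanish. Then $\chi(\EE,\mathcal L)=0$. This is impossible, since $\chi(\EE,\mathcal L)$ is the dimension of the module.
\end{proof}

\section{The trace form and the upper bound}\label{s3}

Throughout this section $H=h^{30h^4}$. Note that $\log_2H\le h^8\le h^d$.

\subsection{Nilpotent elements}\label{nilp}
In characteristic $0$ or $p>h$, nilpotent orbits are classified by the Bala--Carter--Pommerening theorem \cite[\S4]{Ja}. Each orbit contains a Richardson element of a standard distinguished parabolic subalgebra $\mathfrak p$ of a standard Levi subalgebra. The connected center $C$ of the Levi subgroup is a maximal torus in the centralizer of that element. There are at most $3^n$ such data.

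Fix one of them, and let $\mathfrak u\subset\fn$ be the nilradical of $\mathfrak p$. Some maximal minor of $\operatorname{ad}e:\mathfrak p\to\mathfrak u$ is a nonzero polynomial in $e\in\mathfrak u$, of degree at most $\nu$. So it takes a value $\delta_e\ne0$ at a point $e$ with coordinates in $\{0,\dots,\nu\}$. We have
$$|\delta_e|\le\nu!\,(3\nu)^\nu\le H.$$
This $e$ is a Richardson element over $\Q$, and modulo every prime not dividing $\delta_e$. We fix it until \ref{endupper}.

\subsection{A criterion}
Put $B=A'\otimes_{\OO(\g)}R_e$. This is an $X^*(C)$-graded algebra, free of finite rank over $R$. Let $\tau:B\to R$ be the trace on the fiber of $\EE'$ at $(\fb,e)$, and let $q=\dim B_\Q/\rad B_\Q$.

\begin{Lem}\label{crit}
a) The kernel of the form $\tau(aa')$ on $B_\Q$ is $\rad B_\Q$, and $q\le r^2$.

b) Let $p>h$. Suppose that there are $a_1,\dots,a_q\in B$ such that $\det(\tau(a_ia_j))$ is nonzero modulo $p$. Then reduction modulo $p$ is a bijection between the irreducible modules in characteristics $0$ and $p$. Moreover, $B_\kk$ and $B_{\overline\Q}$ have isomorphic Cartan data.
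\end{Lem}

\begin{proof}
a) Lift a primitive idempotent of $B_{\overline\Q}$ to the completion of $A'_{\overline\Q}$ at $e$. It cuts out a nonzero vector bundle on the formal neighborhood of the Springer fiber. The Springer fiber is connected, so this bundle has a nonzero fiber at $(\fb,e)$. Thus every irreducible module occurs in the $r$-dimensional module that defines $\tau$. Both claims follow.

b) Let $O$ be a complete discrete valuation ring of characteristic zero with residue field $\kk$, whose fraction field $K$ splits $B$. Put $\overline B=B_O/(B_O\cap\rad B_K)$. This is a free $O$-module of rank $q$, and $B_\kk/\rad B_\kk$ is a quotient of $\overline B_\kk$.

The radical of $B_\kk$ lies in the kernel of the trace form, so $\dim B_\kk/\rad B_\kk\ge q$. Hence $\overline B_\kk=B_\kk/\rad B_\kk$, and $\overline B$ is a product of matrix algebras over $O$. This proves the first claim.

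Choose primitive idempotents $\epsilon_i\in B_\kk$ of degree zero, one for each irreducible module, and lift them to idempotents of degree zero in $B_O$. Their images in $\overline B$ have rank one and lie in distinct factors. So they also give all the indecomposable projectives over $K$. Both Cartan data are now read off from the ranks of the graded components of the free $O$-modules $\epsilon_iB_O\epsilon_j$.
\end{proof}

\subsection{Generators of the algebra}

\begin{Lem}\label{types}
The $\OO(\g)$-module $A'_\Q$ is generated by the images of homogeneous $G$-maps $V\to A'_\Q$ of degree at most $3L$ in absolute value, where $V$ is irreducible and its weights satisfy $|\pa\mu{\al^\vee}|\le3h$ for every root $\al$.
\end{Lem}

\begin{proof}
By the graded Nakayama lemma, it suffices to bound the constituents of the fiber of $A'_\Q$ at $0\in\g$. By (I) and the Koszul resolution, the class of this fiber as a graded $G$-module is the Euler characteristic on the flag variety of
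$$\sum_i(-1)^i\ \mathcal End(\EE')\otimes{\textstyle\bigwedge^i}(\g/\fb)^*.$$
By the Borel--Weil--Bott theorem, each highest weight $\la$ that occurs satisfies
$$\la+\rho\in W(\mu-\mu'+\eta),$$
with $\mu,\mu'$ weights in $\ch\EE'$ and $\eta\in\Conv(W\rho)$. So $|\pa{\la+\rho}{\al^\vee}|\le2(h+1)+h-1$, which gives the bound on the weights.

The restriction of $\EE'$ to $\fb$ is $T\times\Gm$-equivariantly trivial. So a vector of weight $\mu$ and degree $k$ in its fiber at $0$ gives a basis vector of $M$ of degree $k-\pa\mu{\rho^\vee}$. The latter degree lies in $[0,L]$, and $|\pa\mu{\rho^\vee}|\le L/2$. Hence the fiber of $\mathcal End(\EE')$ has degrees in $[-2L,2L]$. The exterior algebra adds at most $\nu\le L$.
\end{proof}

\subsection{A linear system}\label{system}
Fix $V$ and a degree as in Lemma \ref{types}. Weyl's formula gives $\dim V\le(3h+1)^\nu\le h^{2d}$. The degrees in $V\subset\Psi(V\otimes\OO)$ are at most $3L/2$ in absolute value.

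Call a vector in $V$ \emph{monomial} if it is obtained from a fixed highest weight vector $v_+$ by applying divided powers of the simple $f_\al$. The monomial vectors span a $G$-stable lattice $V_\Z$. The contravariant form with $(v_+,v_+)=1$ is positive definite and is integral on $V_\Z$. By $\mathfrak{sl}_2$-theory, root vectors have operator norm at most $2h\le h^2$. So
\begin{equation}\label{vnorm}
\|v\|\le h^{6L}\le h^{h^4}\qquad\text{for monomial }v.
\end{equation}

Call an element of $M_\la$ \emph{monomial} if it is a pure tensor whose factor in $S^{I_j}$ has the form $\sum_{w\in W_{I_j}}w(m_j)$, with $m_j$ a monomial in the $\omega_i$. These elements span $M_\Q$.

Let $a,b$ be monomial with $\deg a+\deg b\le6L$, and let $z,z'\in Z$. Then $a(z)b(z')$ is a sum of at most $|W|^{2h^3}\le h^{2h^4}$ products, each of at most $3h^3$ weights $w\omega_i$. Such a weight has coordinates of absolute value less than $h$ in the basis $\omega_1,\dots,\omega_n$, and its value at $2\rho^\vee$ is at most $h^3$ in absolute value. Write $\|\cdot\|_1$ for the sum of the absolute values of the coefficients of a polynomial. We obtain
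\begin{equation}\label{abnorm}
\|a(z)b(z')\|_1\le h^{5h^4},\qquad |a(z)b(z')(2\rho^\vee)|\le h^{5h^4}.
\end{equation}

By Lemma \ref{ff}, the maps $V\to A'_\Q$ that we need are the homogeneous $S$-linear maps $\varphi:V\otimes S\to\End_S(M)_\Q$ of the given degree that commute with $X$. Since $M$ is a Frobenius algebra, every homogeneous map of that degree is a rational combination of the \emph{elementary maps}
$$v\ \mapsto\ \Big(m\mapsto(v,w)\,a\int bm\Big).$$
Here $w\in V_\Z$ and $a,b\in M$ are monomial, and $\deg a+\deg b\le3L+3L/2+L\le6L$. By \eqref{int}, the matrix entry of this map at $(z,z')$ is $(v,w)\,a(z)b(z')/\varepsilon(z')$.

\begin{Lem}\label{cramer}
Put $\sigma=h^{14d}$. The maps $\varphi$ commuting with $X$ are spanned over $\Q$ by those among them that are integer combinations of at most $\sigma+1$ elementary maps, with coefficients of absolute value at most $(\sigma H)^\sigma$.
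\end{Lem}

\begin{proof}
Take as unknowns the coefficients of all the elementary maps. The condition on $\varphi$ is
$$\varepsilon(z')\Big((\mu(z)-\mu(z'))\,\varphi(v)_{zz'}-\varphi\big((\xi+f)v\big)_{zz'}\Big)=0 ,$$
for $z,z'\in Z$ and for $v$ in a basis of $V$ consisting of monomial vectors. Each left hand side is a homogeneous polynomial in $n$ variables of degree at most $6L+1$. So the number of scalar equations is at most
$$\dim V\cdot r^2\cdot(6L+2)^n\le h^{2d}h^{10d}h^{2d}=\sigma .$$
Their coefficients are integers. By \eqref{vnorm} and \eqref{abnorm} they are at most $2h^4\cdot h^{2h^4}\cdot h^{5h^4}\le H$ in absolute value.

By Cramer's rule, the solutions of such a system are spanned by vectors that have at most $\sigma+1$ nonzero entries, each of which is up to sign a minor of the system. The number of unknowns plays no role.
\end{proof}

Each $\varphi$ supplied by this lemma sends $V_\Z$ into $\End_S(M)$. By Lemma \ref{ff} over $R$, it defines a map from $V_\Z$ to the integral algebra $A'$. Let $a_{\varphi,v}\in B$ be the image of a monomial vector $v$. By Lemma \ref{types}, the elements $a_{\varphi,v}$ span $B_\Q$ as $V$, the degree, $\varphi$ and $v$ vary.

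\subsection{Evaluation at $e$}
Put
$$\Delta=\big(2^{3L}(3L)!\big)^2\,\big(2\,(h-1)!\big)^{2L}\le h^{5h^4}.$$

\begin{Lem}\label{eval}
For two of the elements above, $\Delta\,\tau(a_{\varphi,v}a_{\varphi',v'})$ is an integer of absolute value at most $(\sigma+1)^2(\sigma H)^{2\sigma}H$.
\end{Lem}

\begin{proof}
Put $\xi_0=2\rho^\vee$. We approach $(\fb,e)$ along the line $x(t)=(\fb,t\xi_0+e)$. For $t\ne0$ there is a unique $g=g(t)\in\exp\fn$ with $g\,x(t)=\kappa(t\xi_0)$. By equivariance, the trace of the product of our two sections at $x(t)$ is
\begin{equation}\label{laurent}
\tr\big(\varphi(gv)\,\varphi'(gv')\big)\big|_{\xi=t\xi_0}.
\end{equation}
This is a polynomial in $t$, and $\tau(a_{\varphi,v}a_{\varphi',v'})$ is its constant term.

We first estimate $g$ as an operator on $V$. Write $g=\sum g_k$ and $e=\sum e_k$, where the $k$-th terms lower $\pa\cdot{\rho^\vee}$ by $k$. Then $g_0=1$, and $g_k=0$ for $k>3L$. The equation $g(t\xi_0+e)=(t\xi_0+f)g$ reads
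$$2kt\,g_k=fg_{k-1}-\sum_{j\ge1}g_{k-j}e_j .$$
So $2^{3L}(3L)!\,g$ preserves $V_\Z[t^{-1}]$. Also $\|f\|+\sum\|e_j\|\le(n+\nu^2)h^2\le h^6$. By induction, the norms of the coefficients of $g_k$, viewed as a polynomial in $t^{-1}$, have sum at most $h^{6k}$. For $g$ the corresponding sum is at most $2h^{18L}\le h^{4h^4}$.

Now expand $\varphi$ and $\varphi'$ into elementary maps. A pair of elementary maps contributes to \eqref{laurent} the Laurent polynomial
$$(gv,w)\,(gv',w')\sum_{z,z'}\frac{a(z)b(z')\,a'(z')b'(z)}{\varepsilon(z')\varepsilon(z)}\,(t\xi_0).$$
The integer $\varepsilon(z)(\xi_0)$ divides $(2(h-1)!)^L$. So $\Delta$ clears all denominators. By \eqref{vnorm} and \eqref{abnorm}, and since $r^2\le h^{h^4}$, the coefficients are then integers of absolute value at most
$$h^{5h^4}\cdot(h^{6h^4})^2\cdot h^{h^4}\cdot(h^{5h^4})^2\le H.$$
It remains to add up the constant terms, with the coefficients given by Lemma \ref{cramer}.
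\end{proof}

\subsection{Proof of Theorem \ref{upper}}\label{endupper}
For each $e$ from \ref{nilp}, choose among the $a_{\varphi,v}$ elements $a_1,\dots,a_q$ that give a basis of $B_\Q/\rad B_\Q$. By Lemmas \ref{crit}(a) and \ref{eval},
$$D_e=\delta_e\det\big(\Delta\,\tau(a_ia_j)\big)$$
is a nonzero integer. Since $\log_2(\sigma H)\le2h^d$, the entries of the matrix are at most $2^{5h^{15d}}$ in absolute value. Since $q\le h^{10d}$, we get $\log_2|D_e|\le7h^{25d}$. Therefore
$$\log_2\prod_e|D_e|\le3^n\cdot7h^{25d}\le h^{26d}.$$

Let $p>h$ be a prime dividing no $D_e$. The reductions of our elements $e$ represent all the nilpotent orbits in $\g_\kk$. By (II), Proposition \ref{gen} and Lemma \ref{crit}(b), the Cartan datum of $\mathcal M_{\kk,e}$ is that of $B_{\overline\Q}$. So it is the same for all such $p$. For $p\gg0$ it is the datum predicted by Lusztig, by \ref{conj}. Hence it is the predicted datum for all such $p$.

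Thus every exceptional prime divides $\prod_eD_e$, and so does $D(G)$. \qed

\section{Construction of torsion}\label{s4}

The notation of this section is independent of that of sections \ref{s2} and \ref{s3}.

\subsection{Networks}
A \emph{cable} $u$ with $t$ \emph{strands} is a list of variables $x_{u,1},\dots,x_{u,t}$. Put $x_u^-=x_{u,1}$ and $x_u^+=-x_{u,t}$. Let $\partial_{u,i}$ be the divided difference operator in $x_{u,i}$ and $x_{u,i+1}$.

A \emph{network} is an ordered set of cables, together with a linear functional $\Phi$ on the integer polynomials in all their variables, obtained by the following rules.
\begin{enumerate}
\item[(N0)] A single cable, with $\Phi$ the constant term, is a network.
\item[(N1)] In a network one may replace $\Phi$ by $\Phi\circ\partial_{u,i}$.
\item[(N2)] Given a first and a second network, choose a shuffle of their ordered sets. Choose any set of pairs $(u,v)$ such that $u$ is in the first network, $v$ is in the second, and $u$ immediately precedes $v$ in the shuffle. The shuffle, with the functional
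$$\Phi(a)=(\Phi_1\otimes\Phi_2)\Big(a\prod_{(u,v)}(x_u^++x_v^-)\Big),$$
is a network. We call it a \emph{join}, and say that $u$ \emph{touches} $v$.
\end{enumerate}
The functional $\Phi$ is supported in a single degree. It kills the ideal generated by the symmetric polynomials of positive degree in any one cable. The integer $\Phi(1)$ is the \emph{value} of the network.

\begin{Prop}\label{euler}
If a network with $N$ strands in total has nonzero value divisible by $p$, then $p$ is a torsion prime for $SL_N$.
\end{Prop}

\begin{proof}
\emph{Step 1: a word.} A \emph{labeling} assigns a cable to each position $1,\dots,N$. The \emph{initial} labeling lists the cables in the order $<$ of the network, each repeated as many times as it has strands. We attach to the network a word $s_{i_1}\cdots s_{i_l}$ in the simple transpositions, and a \emph{final} labeling. The latter lists the cables in the same way, but in another order $\prec$.

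For (N0) the word is empty. For (N1) we append on the right the transposition of the two positions concerned, and call it an \emph{inner} letter. For (N2) the final labeling is that of the first network followed by that of the second. The word is the concatenation, from left to right, of:
\begin{itemize}
\item the two given words, the second shifted past the positions of the first;
\item a reduced word that undoes the shuffle of the strands, whose letters we call \emph{crossings};
\item for each pair $(u,v)$, the transposition of the last position of $u$ with the first position of $v$, which we call a \emph{touch}.
\end{itemize}

Read the word from right to left, starting from the initial labeling, and at each letter either apply the transposition or not. We claim that the final labeling is reached if and only if every crossing is applied and no touch is applied.

The rule (N1) does not affect this claim. For (N2), count the pairs of positions in which a label of the second network precedes a label of the first. Initially this count equals the number of new crossings. It must be zero after they have been read, since the remaining letters do not mix the two groups of positions. The new touches are disjoint transpositions, and applying one of them raises the count. Each new crossing lowers it by at most one. So all the new crossings are applied and none of the new touches is. The claim follows by induction.

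The same induction gives the following facts about the resulting sequence of labelings. Let $(u,v)$ be the labels on which a letter acts. For an inner letter $u=v$. For a touch $u\prec v$. For a crossing $u<v$ and $v\prec u$. The number of crossings is the number of inversions of the final labeling with respect to $<$.

\emph{Step 2: a smooth fiber.} Let $Y$ be the Bott--Samelson variety of sequences of complete flags $F^0,\dots,F^l$ in $\C^N$, where $F^0$ is the standard flag and $F^j$ differs from $F^{j-1}$ at most in the subspace of dimension $i_j$. Let $P$ be the standard parabolic subgroup whose blocks are given by the initial labeling. Let $\pi:Y\to GL_N/P$ send a sequence to the partial flag underlying $F^l$.

The final labeling gives a decomposition $\C^N=\bigoplus V_u$. Adding up the $V_u$ in the order $<$ gives a point $x\in GL_N/P$. The dimension of its Schubert cell is the number of crossings. Let $\C^*$ act on $V_u$ with weight $\chi_u$, where $\chi_u$ strictly decreases along $\prec$. The positive and negative weight parts of the tangent space at $x$ are tangent, respectively, to the Schubert cell and to the opposite cell $\Sigma$. The latter is a transversal slice.

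A $\C^*$-fixed complete flag has a labeling. The components of $Y^{\C^*}$ correspond to sequences of labelings, and each component is a tower of $\mathbb P^1$-bundles. By Step 1 exactly one component $F$ maps to $x$. The projective variety $\pi^{-1}(x)$ therefore has a connected fixed locus. The two ends of a nontrivial orbit would lie in different components of the fixed locus, so $\pi^{-1}(x)=F$. The tower $F$ has one stage for each inner letter.

The normal bundle of $F$ in $Y$ is filtered by the line bundles
$$\mathcal T_j=\mathcal Hom(\gr_{i_j}F^j,\gr_{i_j+1}F^j),$$
one for each crossing and one for each touch. The weight of $\mathcal T_j$ is $\chi_v-\chi_u$. It is positive for crossings and negative for touches. By Borel equivariance $\pi$ is transversal to $\Sigma$, so the normal bundle surjects onto the tangent space of the Schubert cell. Comparing ranks and weights, we see that the kernel is the negative weight part. Thus the normal bundle $\mathcal N$ of $F$ in the smooth variety $\pi^{-1}(\Sigma)$ is filtered by the $\mathcal T_j$ attached to touches.

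Since $\Phi(1)\ne0$, the numbers of touches and of inner letters agree. So $\mathcal N$ has rank $\dim F$. We compute its Euler number by integrating down the tower, from $j=l$ to $j=1$, in terms of the classes $x_i=-c_1(\gr_iF^j)$. An inner letter applies $\partial_{i_j}$. A crossing exchanges two variables. A touch multiplies by $x_{i_j}-x_{i_j+1}=-(x_u^++x_v^-)$. At $j=0$ all the $x_i$ vanish. Hence the Euler number of $\mathcal N$ is $\pm\Phi(1)$.

\emph{Step 3: the intersection form.} Pull $\pi$ back to the complete flag variety. The direct image of the constant sheaf is a parity complex, and the dimensions of its stalks do not depend on the field of coefficients. Over the largest Schubert cell above that of $x$, the slice and the fiber are the same as in Step 2.

By \cite[\S3]{JMW}, the multiplicity in the direct image of the parity sheaf of this cell, in the middle degree, is the rank of the intersection form on the top homology of $F$. This form is the $1\times1$ matrix given by the Euler number of $\mathcal N$ (see \cite[\S3]{W2}). So the multiplicity is $1$ over $\Q$ and $0$ over $\mathbb F_p$. If $p$ were not a torsion prime, the stalk dimensions would force the two multiplicities to agree.
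\end{proof}

\subsection{Computing an integer on five strands}

\begin{Lem}\label{five}
For every integer $a\ge0$ there is a functional $\phi_a$ on $\Z[x_1,\dots,x_5]$ with the following properties. It is the constant term composed with a word in the operators $\partial_i$ and multiplication by $x_1$. It uses at most $11\lfloor\log_2(a+1)\rfloor$ multiplications. It is supported in degree one, and
$$\phi_a(x_1)=a,\qquad\phi_a(-x_5)=1 .$$
\end{Lem}

\begin{proof}
Put $\varpi_j=x_1+\dots+x_j$ and $\varpi_0=0$. For $k=1,2,3$ consider the operator $\Gamma_k=\partial_k\cdots\partial_1x_1^k$ of degree zero. Direct computation gives $\Gamma_kx_1=\varpi_{k+1}$ and $\Gamma_kx_j=x_{j-1}$ for $2\le j\le k$. Hence
$$\Gamma_k\varpi_j=\varpi_{j-1}+\varpi_{k+1}\quad(j\le k),\qquad\Gamma_k\varpi_j=\varpi_j\quad(j>k).$$
Record a functional by its values $(c_1,c_2,c_3,c_4)$ on $\varpi_1,\dots,\varpi_4$. Composing it on the right with $\Gamma_1$, $\Gamma_2$ or $\Gamma_3$ gives, respectively,
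$$(c_2,c_2,c_3,c_4),\qquad(c_3,\,c_1+c_3,\,c_3,\,c_4),\qquad(c_4,\,c_1+c_4,\,c_2+c_4,\,c_4).$$
So composition with $\Gamma_3\Gamma_1$ turns $(a,a,a,1)$ into $(a+1,a+1,a+1,1)$, using $4$ multiplications. Composition with $\Gamma_2\Gamma_1\Gamma_3\Gamma_1$ turns it into $(2a+1,2a+1,2a+1,1)$, using $7$.

Start from $\partial_4$, which gives $(0,0,0,1)$. Any $a$ is reached from $0$ by $\lfloor\log_2(a+1)\rfloor$ steps of the form $a\mapsto2a+1$ or $a\mapsto2a+2$. Finally $\phi_a(-x_5)=\phi_a(\varpi_4)$, because $\phi_a$ kills $\varpi_5$.
\end{proof}

\subsection{Computing many integers at once}

\begin{Lem}\label{butterfly}
Let $b\ge1$, $m\ge44b+1$ and $K\le2^{m-2}$, and let $0\le a_1,\dots,a_K\le2^{2b}$ be integers. There is a network with $2^m$ cables, of which $K$ have five strands and the others have one, with the following functional. It is the tensor product of $\phi_{a_1},\dots,\phi_{a_K}$ on the large cables, taken in their order, with the constant term on the small ones.
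\end{Lem}

\begin{proof}
Index the cables by $u\in\{0,1\}^m$. Construct a network recursively as the join of the networks on $\{u_1=0\}$ and on $\{u_1=1\}$. By induction these two are ordered in the same way by $(u_2,\dots,u_m)$. Shuffle them so that $(0,u')$ immediately precedes $(1,u')$ for every $u'$. At the $j$-th level of the recursion, a cable with $u_j=1$ may then be touched by the cable that differs from it only in the $j$-th digit. Arbitrary divided differences may be inserted between the levels.

At least $2^{m-2}$ indices have an even number of ones, and at least $(m-1)/2$ of them. Indeed, one may take any word of length $m-1$ with at least $(m-1)/2$ ones and append a parity digit. Put the large cables at $K$ of these indices.

All the neighbors of a large cable $u$ have one strand, so their variables act by zero. A touch at a level with $u_j=1$ therefore acts as multiplication by $x_{u,1}$. So on each large cable, independently, we can realize any word with at most $(m-1)/2$ multiplications by $x_{u,1}$. By Lemma \ref{five}, $\phi_{a_i}$ needs at most $22b$ of them.
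\end{proof}

\subsection{Assembling the digits}

\begin{Prop}\label{digits}
Let $b\ge1$, $m\ge44b+1$ and $k=2^{m-3}$. For every positive integer $q\le2^{bk}$ there is a network with at most $27k$ strands whose value is a nonzero multiple of $q$.
\end{Prop}

\begin{proof}
Let $1\le a_j,a_j'\le2^{2b}$ for $1\le j<k$; we choose them at the end. Lemma \ref{butterfly} gives a network $\mathcal G$ with at most $16k$ strands, whose large cables $g_1,g_1',\dots,g_{k-1},g_{k-1}'$ carry the functionals $\phi_{a_j}$ and $\phi_{a_j'}$.

We use two further kinds of cable. A \emph{relay} has two strands and the functional given by $\partial_1$. It sends both $x^-$ and $x^+$ to $1$. A \emph{junction} has three strands and the functional given by $\partial_2\partial_1$. It sends both $(x^-)^2$ and $x^-x^+$ to $1$.

By repeated joins with trivial shuffles, form three networks:
\begin{itemize}
\item $\mathcal Z$: relays $z_1,\dots,z_k$, where $z_j$ touches $z_{j+1}$;
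\item $\mathcal U$: cables $u_1,v_1,u_2,v_2,\dots,v_{k-1},u_k$, where $v_j$ touches $u_{j+1}$; here $u_2,\dots,u_{k-1}$ are junctions and the other cables are relays;
\item $\mathcal W$: relays $w_1,w_1',\dots,w_{k-1},w_{k-1}'$, where $w_j$ touches $w_j'$.
\end{itemize}
They have at most $11k$ strands together. Now make three more joins.
\begin{enumerate}
\item Join $\mathcal G$ with $\mathcal W$. Place $w_j$ just after $g_j$ and $w_j'$ just after $g_j'$, and let these pairs touch.
\item Join $\mathcal U$ with the result. Place $u_j$ just before $g_j$ and $v_j$ just before $g_j'$ for $j<k$, and let these pairs touch. Place $u_k$ last.
\item Join $\mathcal Z$ with the result. Place $z_j$ just before $u_j$, and let these pairs touch.
\end{enumerate}

We compute the value. The cable $g_j$ occurs in the factors $(x_{u_j}^++x_{g_j}^-)(x_{g_j}^++x_{w_j}^-)$, and $\phi_{a_j}$ turns them into $x_{u_j}^++a_jx_{w_j}^-$. Likewise $g_j'$ gives $x_{v_j}^++a_j'x_{w_j'}^-$. Applying the functionals of the relays $w_j$ and $w_j'$ leaves $a_j'x_{u_j}^++a_jx_{v_j}^+$. Applying that of $v_j$ leaves
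\begin{equation}\label{rail}
a_j'\,x_{u_j}^++a_j\,x_{u_{j+1}}^- .
\end{equation}

The relays $z_1,\dots,z_k$ need total degree $k$, and the touches between them supply $k-1$. So exactly one factor $x_{z_j}^++x_{u_j}^-$ contributes its first term. For each $j$, the terms in the touches between the $z_i$ can then be chosen in exactly one way. Thus $\mathcal Z$ contributes
$$\sum_{j=1}^k\ \prod_{i\ne j}x_{u_i}^- .$$
Consider the $j$-th summand. The degrees needed by $u_1,\dots,u_k$ are $1,2,\dots,2,1$. They force the choice of the second term in the $i$-th factor \eqref{rail} for $i<j$, and of the first term for $i\ge j$. Each junction then receives $(x^-)^2$ or $x^-x^+$. Therefore
$$\Phi(1)=\sum_{j=1}^k\ \prod_{i<j}a_i\prod_{j\le i<k}a_i' .$$

Put $\beta=2^b$. Choose digits $d_1,\dots,d_k\in\{1,\dots,\beta\}$, and set $a_i=\beta d_{i+1}$ and $a_i'=d_i$. Then
$$\Phi(1)=d_2\cdots d_{k-1}\sum_{j=1}^kd_j\beta^{j-1}.$$
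As the digits vary, the last sum runs through $\beta^k$ consecutive positive integers. One of them is divisible by $q$.
\end{proof}

\subsection{Proof of Theorem \ref{lower}}
a) Let $m$ be the largest integer with $27\cdot2^{m-3}\le n$. Put $k=2^{m-3}$ and $b=\lfloor(m-1)/44\rfloor$. Then $k>n/54$ and $b\ge\frac1{44}\log_2n-2$. Since $54\cdot44<2400$, for large $n$ we have
$$2^{bk}\ge n^{n/2400}.$$
By Propositions \ref{digits} and \ref{euler}, every prime $p\le2^{bk}$ is a torsion prime for some $SL_N$ with $N\le n$. Schubert varieties for $SL_N$ are Schubert varieties for $SL_n$, so $p$ is a torsion prime for $SL_n$.

b) Suppose that Lusztig's character formula holds for $G_\kk$ with $p>h$. By Soergel's theorem \cite{So} (see also \cite[\S7]{W1}), the indecomposable parity sheaves on the flag variety of the Langlands dual group then have the same stalk dimensions as the rational intersection complexes. That group has a Levi subgroup of type $A_{n-1}$. So $p$ is not a torsion prime for $SL_n$, and $p>n^{n/2400}$ by (a).

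Hence the formula fails for $h<p\le n^{n/2400}$, and these primes are exceptional by Lemma \ref{LCF}. \qed

\end{document}
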